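# Hyperelliptic abelian functions as a module over the commuting flows: a proof of the Nakayashiki–Smirnov conjectures

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove, in every genus, the conjectures of Nakayashiki and Smirnov (2000) on the cohomology of the Mumford system and on the free resolution of the ring of hyperelliptic abelian functions over the invariant differential operators. The resolution was previously known in genus at most three. We deduce an explicit linear basis of this ring. The method also proves the Babelon–Bernard–Smirnov conjecture on KdV fields and Smirnov's two conjectures on the classical and quantum periodic Toda chain.

## 1. Introduction

### 1.1. The Mumford systems

Fix integers $n>m\ge1$, and put $N=m+n$ and $r=n-m$. Let $A$ be the polynomial ring over $\mathbb C$ in the coefficients of
$$a(z)=\sum_{i=1}^m a_iz^{m-i},\qquad b(z)=z^m+\sum_{i=1}^m b_iz^{m-i},\qquad c(z)=z^n+\sum_{i=1}^n c_iz^{n-i}.$$
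Write $f=a^2+bc=\sum_{i=0}^N f_iz^{N-i}$, so $f_0=1$. Put $F=\mathbb C[f_1,\dots,f_N]$ and $F_+=(f_1,\dots,f_N)$. For polynomials $p,h$ set
$$\langle p,h\rangle=\frac{p(z)h(w)-h(z)p(w)}{z-w}.$$
Write $c=Ub+\rho$ with $\deg_z\rho<m$. Define derivations $D_1,\dots,D_m$ of $A$ by $D(w)=\sum_jD_jw^{m-j}$ and
$$D(w)b(z)=\langle a,b\rangle,\quad D(w)a(z)=\tfrac12\langle b,\rho\rangle,\quad D(w)c(z)=\langle\rho,a\rangle-U(z)\langle a,b\rangle. \tag{1}$$
They commute and annihilate $F$ (see §3). Up to a common constant factor, they are the flows of the Mumford system if $r=1$, and of the even Mumford system if $r=2$ [M, IY].

Put $\mathcal D=\mathbb C[D_1,\dots,D_m]$ and consider the complex
$$C^k=A\otimes\Lambda^k(dt_1,\dots,dt_m),\qquad d=\sum_j dt_j\wedge D_j .$$
For a commutative $F$-algebra $S$, a subscript $S$ denotes $\otimes_FS$. The subscript $0$ refers to $S=F/F_+$, that is, to the most singular curve $y^2=z^N$.

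Suppose $r=1$ and $m=g$. Specializing $f$ to a squarefree polynomial turns $A$ into $\mathcal A=\mathcal O(J\setminus\Theta)$, where $J$ is the Jacobian of $y^2=f(z)$ and $\Theta$ is its theta divisor. In this setting Nakayashiki and Smirnov conjectured the following.

* **(NS1)** The spaces $H^k(C_0)$ are finite-dimensional [NS, Conjecture 1].
* **(NS2)** The modules $H^k(C)$ are free over $F$, and their formation commutes with specialization to every fibre, singular or not [NS, Conjecture 2].
* **(NS3)** The ring $\mathcal A$ and its associated graded ring for the KP filtration are generated over $\mathcal D$ by the minors of Klein's matrix $(\wp_{ij})$. Both have the free resolution (2) below. See [NS], and the formulation in [N2, Conjecture 1].

### 1.2. Previous results

Conjecture (NS3) is classical for $g=1$. Cho and Nakayashiki [CN] constructed a resolution whenever the theta divisor is smooth, which covers $g=2$ but no hyperelliptic Jacobian of higher genus. Nakayashiki [N2] proved the case $g=3$, where $\Theta$ has one double point. To my knowledge no case $g\ge4$ was known.

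The Betti numbers of the smooth fibres were computed by Nakayashiki [N1] for $r=1$, and by Inoue and Yamazaki [IY] for $r=2$. For $C_0$ in general genus only the graded Euler characteristic was known. Even finite-dimensionality is recorded as open in [IY, §3.1].

### 1.3. New results

**Theorem A.** *Let $n>m\ge1$. There are a graded free $F$-module $V$ of rank $N-1$, elements $\varepsilon_1,\dots,\varepsilon_m\in V$ and $\omega\in\Lambda^2V$, and an $F$-algebra homomorphism $\varphi$ from $W=\Lambda V/(\omega)$ to the closed forms in $C$, such that $\varphi(\varepsilon_j)=dt_j$ and the following hold.*

1. *For $0\le k\le m$, the module $W^k$ is free of rank $\binom{N-1}{k}-\binom{N-1}{k-2}$.*
2. *For every commutative $F$-algebra $S$, the sequence*
$$0\to\mathcal D\otimes W_S^0\xrightarrow{\delta}\mathcal D\otimes W_S^1\xrightarrow{\delta}\cdots\xrightarrow{\delta}\mathcal D\otimes W_S^m\xrightarrow{\mathrm{ev}}C_S^m\to0 \tag{2}$$
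*is exact. Here $\delta(P\otimes x)=\sum_jD_jP\otimes\varepsilon_j\wedge x$ and $\mathrm{ev}(P\otimes x)=P\varphi(x)$.*
3. *For every such $S$, the map $\varphi$ induces isomorphisms $W_S^k\cong H^k(C_S)$ for $0\le k\le m$.*

For $r=1$ this proves (NS1) and (NS2).

Let $\sigma(u_1,\dots,u_g)$ be Klein's sigma function, indexed as in [N2]. Put $\partial_i=\partial/\partial u_i$, $\zeta_i=\partial_i\log\sigma$ and $\wp_{ij}=-\partial_i\zeta_j$.

**Theorem B.** *Conjecture (NS3) holds for every smooth hyperelliptic curve. The resolution of $\mathcal A$ is (2), where $V$ has basis $\varepsilon_1,\dots,\varepsilon_g,\mu_1,\dots,\mu_g$, the two-form is $\omega=\sum\varepsilon_i\wedge\mu_i$, and evaluation is given by $\varepsilon_i\mapsto du_i$, $\mu_i\mapsto d\zeta_i$.*

*Moreover, a linear basis of $\mathcal A$ consists of $1$ and the functions*
$$\partial_{l_1}\cdots\partial_{l_s}\det(\wp_{i_\alpha j_\beta})_{1\le\alpha,\beta\le k}\qquad(1\le k\le g,\ s\ge0),$$
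*with indices in $\{1,\dots,g\}$ satisfying*
$$i_1<\dots<i_k,\qquad j_1<\dots<j_k,\qquad i_\alpha\le j_\alpha,\qquad j_1\le l_1\le\dots\le l_s .$$

**Theorem C.**

1. *The ring $\mathbb C[u,u',u'',\dots]$ is spanned by the iterated derivatives, along the KdV flows, of polynomials in the Gelfand–Dickey densities $S_2,S_4,\dots$.*
2. *Consider the periodic Toda chain, with integrals of motion $t_i$ and elementary symmetric functions $\pm b_i$ of the separated coordinates. Every classical observable is a sum of iterated Hamiltonian derivatives of polynomials in the $t_i$ and $b_i$. Every quantum observable is a finite sum of products $G_L(t)\,P(b)\,G_R(t)$ with $G_L,P,G_R$ polynomials.*

Part 1 is the conjecture of Babelon, Bernard and Smirnov [BBS], stated as Conjecture 1 in [N3]. It makes both resolutions in [N3] unconditional. Part 2 is Conjectures 1 and 2 of Smirnov [S], on which his description of all matrix elements by deformed abelian integrals rests. The definitions are recalled in §7.

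### 1.4. Method

Our argument resembles in outline the scheme that Cho, Mironov and Nakayashiki [CMN] use for Baker–Akhiezer modules. One restricts the module, passes to the associated graded module, and proves a generation statement there. An identity of characters then excludes further relations.

For $r=1$, the complex $\mathcal D\otimes W$, its exactness below the top degree, and the character count are due to [NS]. The exact forms used in §4 are the classical ones, as in [S, NS]. The missing step was generation. We obtain it by restricting to the infinitesimal neighbourhoods of the common zero of the flows on the most singular fibre. There the flows become multiplication by power sums, as in the symbolic calculus of Gelfand and Dickey [GD].

## 2. The generation lemma

Let $R=\bigoplus_{k\ge0}R_k$ be a commutative graded algebra whose degree-zero part is $\mathbb C$, and let $\mathfrak m=R_{>0}$. Let $(D_j)$ be a family of commuting derivations of $R$, each homogeneous of positive degree. Let $\mathcal D$ be the polynomial ring on the $D_j$.

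**Lemma 1.** *Let $O'\subset O$ be commutative unital $\mathbb C$-algebras, and let $h_j\in O$ satisfy $O=O'+\sum_j\mathbb Ch_j$. Let $\lambda:O\to\mathfrak m$ be a linear map that is surjective modulo $\mathfrak m^2$ and satisfies*
$$D_j\lambda(p)\equiv\lambda(h_jp)\pmod{\mathfrak m^2}\qquad(p\in O).$$
*Suppose that the unital subalgebra $B$ generated by $\lambda(O')$ is graded. Then $R=\mathcal DB$.*

*Proof.* Fix $s\ge1$. The map
$$\pi:O^{\otimes s}\to\mathfrak m^s/\mathfrak m^{s+1},\qquad p_1\otimes\dots\otimes p_s\mapsto\lambda(p_1)\cdots\lambda(p_s),$$
is surjective and invariant under the symmetric group $\mathfrak S_s$. So it is surjective on the algebra $\Gamma=(O^{\otimes s})^{\mathfrak S_s}$.

For $p\in O$, let $p^{(i)}$ be $p$ placed in the $i$-th factor, and put $[p]=\sum_ip^{(i)}$. The Leibniz rule gives
$$D_j\pi(x)=\pi([h_j]\,x). \tag{3}$$

By polarization, $\Gamma$ is spanned by the elements $p^{\otimes s}=p^{(1)}\cdots p^{(s)}$. By Newton's identities, $p^{\otimes s}$ is a polynomial in $[p],[p^2],\dots,[p^s]$. Hence the elements $[p]$ generate $\Gamma$ as an algebra.

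Since $[p]$ is linear in $p$, the algebra $\Gamma$ is generated by the $[h_j]$ and the $[p']$ with $p'\in O'$. A product of elements $[p']$ lies in $O'^{\otimes s}$, so its image under $\pi$ is represented by an element of $B\cap\mathfrak m^s$. Now (3) gives $\mathfrak m^s\subset\mathcal DB+\mathfrak m^{s+1}$.

Thus $R=\mathcal DB+\mathfrak m^s$ for all $s$. Since $\mathcal DB$ is graded and $\mathfrak m^s$ lies in degrees at least $s$, the lemma follows. ∎

**Corollary 2.** *Suppose that $\mathfrak m/\mathfrak m^2$ is spanned by homogeneous elements $a_i,b_i$, $1\le i\le m$. Set $a_i=b_i=0$ for $i>m$. Suppose that, for some $r\ge1$ and all $1\le i,j\le m$,*
$$D_jb_i\equiv-a_{i+j-1},\qquad D_ja_i\equiv-b_{i+j-1+r}\pmod{\mathfrak m^2}. \tag{4}$$
*Then $R=\mathcal D\cdot\mathbb C[b_1,\dots,b_m]$.*

*Proof.* Take $O=\mathbb C[x,y]/(x^m,y^2-x^r)$, $O'=\mathbb C[x]/(x^m)$ and $h_j=yx^{j-1}$. Put $\lambda(x^{i-1})=b_i$ and $\lambda(yx^{i-1})=-a_i$. ∎

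We will verify (4) with the following identity. Suppose that $b-z^m$ and $p=\sum_{k=0}^mp_kz^{m-k}$ have coefficients in $\mathfrak m$, and set $p_k=0$ for $k>m$. Then
$$\langle b,p\rangle\equiv\langle z^m,p\rangle=\sum_{i,j=1}^mp_{i+j-1}z^{m-i}w^{m-j}\pmod{\mathfrak m^2}. \tag{5}$$

## 3. The Mumford systems

### 3.1. Grading

Put $\deg z=\deg w=2$, $\deg b_i=\deg c_i=2i$ and $\deg a_i=r+2i$. Then $\deg f_i=2i$ and $\deg D_j=r+2j-2$. We set $\deg dt_j=-\deg D_j$.

The equations $a=0$, $f=z^N$ define only the origin. So $a_1,\dots,a_m,f_1,\dots,f_N$ is a homogeneous system of parameters of the polynomial ring $A$. Consequently $F$ is a polynomial ring and $A$ is a graded free $F$-module.

Write $\operatorname{ch}$ for the Hilbert series in $q$, and $\begin{bmatrix}N\\ m\end{bmatrix}$ for the Gaussian binomial coefficient in $q^2$. From $\operatorname{ch}A_0=\operatorname{ch}A/\operatorname{ch}F$ and $\sum_j\deg D_j=m(n-1)$ we get
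$$\frac{\operatorname{ch}C_0^m}{\operatorname{ch}\mathcal D}=q^{-m(n-1)}\begin{bmatrix}N\\ m\end{bmatrix}\frac{1-q^r}{1-q^N}. \tag{6}$$

### 3.2. Separated variables

By (1),
$$D(w)f(z)=a(z)\langle b,\rho\rangle+b(z)\langle\rho,a\rangle+\rho(z)\langle a,b\rangle=0,$$
because the numerator is a determinant with two equal rows.

Let $K$ be the splitting field of $b=\prod_i(z-z_i)$ over $\operatorname{Frac}A$. Put $y_i=a(z_i)$, so that $y_i^2=f(z_i)$. By interpolation, the $z_i$ and $y_i$ generate $K$ over $L=\operatorname{Frac}F$. The extension $K/L$ has transcendence degree $m$, so the $z_i$ form a transcendence basis.

The $D_j$ extend to $L$-derivations of $K$. Differentiating $b(z_i)=0$ gives
$$D(w)z_i=y_i\,\frac{b(w)}{(w-z_i)\,b'(z_i)}. \tag{7}$$
In the de Rham complex $\Omega^\bullet_{K/L}$, put
$$\eta(p)=\sum_{i=1}^mp(z_i)\frac{dz_i}{y_i}\qquad(p\in A[z]).$$
This form depends only on $p$ modulo $b$, and it is closed if $p\in F[z]$.

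By (7) and Lagrange interpolation, the closed forms $dt_j:=\eta(z^{m-j})$ are the basis dual to $D_1,\dots,D_m$. Hence the $D_j$ commute, and $C$ is a differential subalgebra of $\Omega^\bullet_{K/L}$. Moreover $\eta(p)\in C^1$ for all $p\in A[z]$, and $\eta$ shifts degrees by $2-N$.

### 3.3. Generation

**Proposition 3.** $A_0=\mathcal D\cdot\mathbb C[b_1,\dots,b_m]$.

*Proof.* Work in $R=A_0$ modulo $\mathfrak m^2$. The equation $a^2+bc=z^N$ gives
$$c-z^n\equiv-z^r(b-z^m).$$
Thus the $a_i$ and $b_i$ span $\mathfrak m/\mathfrak m^2$. Also $c-z^rb\equiv-2z^r(b-z^m)$. Taking the remainder modulo $b$, we obtain
$$\rho\equiv-2\sum_{k=1}^mb_{k+r}z^{m-k}.$$
Now (1) and (5) give (4), and Corollary 2 applies. ∎

## 4. Construction of $\varphi$

Let $V\subset F[z]$ be the free $F$-module with basis $v_i=z^i$, $0\le i\le N-2$. We grade it by $\deg v_i=2i+2-N$, so that $\eta:V\to C^1$ preserves degrees. Extend $\eta$ multiplicatively to $\Lambda V$.

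For $h\in F[z]$, the symmetric expression $\sum_ih(z_i)a(z_i)$ lies in $A$. Its differential is $\eta(h'f+\frac12hf')$. For $h=z^k$, the polynomial $h'f+\frac12hf'$ has leading term $(k+N/2)z^{k+N-1}$. Therefore
$$\eta(F[z])\subset\eta(V)+dA. \tag{8}$$

Define an element of degree zero by
$$\omega=\sum_{\substack{0\le i<l\\ i+l\le N-2}}(l-i)\,f_{N-2-i-l}\;v_i\wedge v_l .$$

**Lemma 4.** *We have $\eta(\omega)=-2\,d\theta$ for a form $\theta\in C^1$ of degree zero.*

*Proof.* Put
$$\theta=\sum_{i\ne j}\frac{y_i-y_j}{z_i-z_j}\,\frac{dz_j}{y_j}.$$
This is $\eta(p)$ for
$$p(z)=\sum_i\frac{a(z_i)-a(z)}{z_i-z}-a'(z)\in A[z],$$
so it lies in $C^1$ and has degree zero. We have
$$y_i\frac{\partial}{\partial z_i}\frac{y_i-y_j}{z_i-z_j}=\frac{f'(z_i)}{2(z_i-z_j)}-\frac{f(z_i)-y_iy_j}{(z_i-z_j)^2}.$$
The terms containing $y_iy_j$ cancel on antisymmetrizing. Hence
$$d\theta=\sum_{i<j}G(z_i,z_j)\frac{dz_i}{y_i}\wedge\frac{dz_j}{y_j},\qquad G(z,w)=\frac{f'(z)+f'(w)}{2(z-w)}-\frac{f(z)-f(w)}{(z-w)^2}.$$
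A monomial $z^k$ of $f$ contributes $\frac12\sum_{i+l=k-2}(i-l)z^iw^l$ to $G$, as one checks by multiplying by $z-w$. On the other hand, the coefficient of $\frac{dz_i}{y_i}\wedge\frac{dz_j}{y_j}$ in $\eta(p)\wedge\eta(h)$ is $p(z_i)h(z_j)-h(z_i)p(z_j)$. Comparing with the definition of $\omega$ proves the lemma. ∎

For $1\le j\le m$, put
$$\varepsilon_j=v_{m-j},\qquad \mu_j=\sum_{l=m-j+1}^{n-2+j}(l-m+j)\,f_{n-2+j-l}\,v_l .$$
The last term of $\mu_j$ is $(r+2j-2)v_{n-2+j}$, whose coefficient is a nonzero constant. So $v_0,\dots,v_{n-2},\mu_1,\dots,\mu_m$ is a homogeneous basis of $V$. In this basis
$$\omega=\sum_j\varepsilon_j\wedge\mu_j+\omega',$$
where $\omega'$ involves only $v_m,\dots,v_{n-2}$.

Write $2\theta=\sum_j\theta_jdt_j$ with $\theta_j\in A$. By Lemma 4, $\eta(\omega)=\sum_jdt_j\wedge d\theta_j$. Define
$$\varphi(v_i)=\eta(v_i)\quad(i\le n-2),\qquad\varphi(\mu_j)=\eta(\mu_j)-d\theta_j .$$
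Then $\varphi$ preserves degrees, takes values in closed forms, and satisfies $\varphi(\varepsilon_j)=dt_j$ and $\varphi(\omega)=0$. It therefore defines a homomorphism on $W=\Lambda V/(\omega)$. Since $\mathrm{ev}\,\delta(P\otimes x)=P\,d\varphi(x)=0$, the sequence (2) is a complex.

**Proposition 5.** *The map $\mathrm{ev}:\mathcal D\otimes W_0^m\to C_0^m$ is surjective.*

*Proof.* Put $dt=dt_1\wedge\dots\wedge dt_m$. By Proposition 3, the space $H^m(C_0)=C_0^m/\sum_jD_jC_0^m$ is spanned by $\mathbb C[b_1,\dots,b_m]\,dt$. We have
$$\eta(z^{l_1})\wedge\dots\wedge\eta(z^{l_m})=\frac{\det(z_i^{\,l_j})}{\det(z_i^{\,m-j})}\,dt .$$
Schur polynomials in the $z_i$ span $\mathbb C[b_1,\dots,b_m]$, so these products span $H^m(C_0)$.

By (8), each factor differs from an element of $\varphi(V)$ by an exact form. All the factors are closed, so $\varphi(W^m)$ spans $H^m(C_0)$. The graded Nakayama lemma over $\mathcal D$ finishes the proof. ∎

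## 5. Proof of Theorem A

**Step 1: freeness of $W^k$.** Modulo $F_+$, we have
$$\omega=\sum_{i<l,\ i+l=N-2}(l-i)\,v_i\wedge v_l .$$
This bivector has rank $2\lfloor(N-1)/2\rfloor\ge2m$. By the Lefschetz theorem of linear algebra,
$$\omega\wedge:\Lambda^kV_0\to\Lambda^{k+2}V_0\quad\text{is injective for }k\le m-1. \tag{9}$$
A graded map of finite free $F$-modules that is injective modulo $F_+$ is split injective. This proves part 1.

**Step 2: exactness below the top degree, modulo $F_+$.** The complex $(\mathcal D\otimes\Lambda V_0,\delta)$ is the Koszul complex of $D_1,\dots,D_m$ tensored with an exterior algebra. It is therefore exact in degrees less than $m$.

Let $k<m$, and suppose that $x\in\mathcal D\otimes\Lambda^kV_0$ satisfies $\delta x=\omega y$. Then $\omega\,\delta y=0$, so $\delta y=0$ by (9). Write $y=\delta y'$. Then $\delta(x-\omega y')=0$, so $x=\omega y'+\delta x'$ for some $x'$. Thus $\mathcal D\otimes W_0^\bullet$ is exact in degrees less than $m$.

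**Step 3: the character count.** Let $Q$ be the cokernel of $\delta:\mathcal D\otimes W_0^{m-1}\to\mathcal D\otimes W_0^m$. By Steps 1 and 2,
$$\frac{\operatorname{ch}Q}{\operatorname{ch}\mathcal D}=\sum_{k=0}^m(-1)^{m-k}\bigl(\operatorname{ch}\Lambda^kV_0-\operatorname{ch}\Lambda^{k-2}V_0\bigr)=\operatorname{ch}\Lambda^mV_0-\operatorname{ch}\Lambda^{m-1}V_0 .$$
We have $\operatorname{ch}\Lambda^kV_0=q^{-k(N-1-k)}\begin{bmatrix}N-1\\ k\end{bmatrix}$. So the right side equals
$$q^{-m(n-1)}\begin{bmatrix}N\\ m\end{bmatrix}\frac{(1-q^{2n})-q^r(1-q^{2m})}{1-q^{2N}} .$$
The numerator of the fraction is $(1-q^r)(1+q^N)$. By (6), $\operatorname{ch}Q=\operatorname{ch}C_0^m$. The graded surjection $Q\to C_0^m$ of Proposition 5 is therefore an isomorphism. This proves that (2) is exact for $S=F/F_+$.

**Step 4: arbitrary $S$.** For $S=F$, the sequence (2) is a bounded complex of graded free $F$-modules with degrees bounded below. It is exact modulo $F_+$. By Nakayama's lemma its last map is surjective, and hence split. The kernel is again graded free, and its formation commutes with reduction modulo $F_+$.

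Repeating this argument from right to left shows that (2) is split exact over $F$. It therefore stays exact after any base change. This proves part 2.

**Step 5: cohomology.** Give $\mathcal D\otimes C_S^\bullet$ the differential
$$\sum_j(D_j\otimes1-1\otimes D_j)\,dt_j\wedge .$$
The operators $D_j\otimes1-1\otimes D_j$ form a regular sequence on $\mathcal D\otimes A_S$, as one sees by filtering by the polynomial degree in $\mathcal D$. The map $P\otimes x\mapsto Px$ identifies the quotient by them with $A_S$. So this complex is a free $\mathcal D$-resolution of $C_S^m$.

Because $\varphi$ takes closed values, $1\otimes\varphi$ is a chain map from the resolution (2) to this one. It lifts the identity of $C_S^m$, so it is a homotopy equivalence. Reducing modulo $(D_1,\dots,D_m)$ shows that
$$\varphi:(W_S^{\le m},0)\to(C_S,-d)$$
is a quasi-isomorphism. This proves part 3. ∎

## 6. Proof of Theorem B

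Let $r=1$ and $m=g$, and fix a squarefree value of $f$. We use the following classical facts; see [M] and [N2, §3].

* The specialization of $A$ is $\mathcal A=\mathcal O(J\setminus\Theta)$.
* The $D_j$ become the $\partial_j$, up to a common nonzero constant factor.
* The function $b_1$ becomes a nonzero constant multiple of $\wp_{11}$.

The KP filtration of $\mathcal A$ is, by definition, the filtration induced by the grading of $A$. Since $A$ is graded free over $F$, the associated graded ring is $A_0$.

### 6.1. Identification of the generators

Here the $\varepsilon_i,\mu_i$ form a basis of $V$, and $\omega=\sum\varepsilon_i\wedge\mu_i$. Write $\varphi(\mu_i)=\sum_jp_{ij}dt_j$, where $p_{ij}\in A$ has degree $2i+2j-2$. The equation $\varphi(\omega)=0$ says that $p_{ij}=p_{ji}$. Closedness then says that $D_kp_{ij}$ is symmetric in all three indices. In particular,
$$D_1^2p_{ij}=D_iD_jp_{11}. \tag{10}$$

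The degree-two part of $A$ has basis $b_1,f_1$. By Theorem A, the minors of $(p_{ij})$, including $1$, generate $A_0$ over $\mathcal D$. So $p_{11}$ spans the degree-two part of $A_0$. It follows that on $J$ we have $p_{11}=\gamma\wp_{11}+\text{const}$ with $\gamma\ne0$. By (10),
$$\partial_1^2(p_{ij}-\gamma\wp_{ij})=0 .$$

The divisor $\Theta$ is irreducible and ample, so it is not invariant under a one-parameter group of translations. Hence $\partial_1$ is transverse to $\Theta$ at a general point, and it raises the order of any pole along $\Theta$. Therefore $p_{ij}-\gamma\wp_{ij}$ has no poles, and equals a constant $s_{ij}=s_{ji}$.

The substitution $\mu_i\mapsto-\gamma^{-1}(\mu_i-\sum_js_{ij}\varepsilon_j)$ fixes the $\varepsilon_j$ and multiplies $\omega$ by a nonzero scalar. Up to constant rescaling, it turns (2) into the resolution of $\mathcal A$ defined by $du_i$ and $d\zeta_i$.

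The symbol of $\wp_{ij}$ in degree $2i+2j-2>0$ is the class of $\gamma^{-1}p_{ij}$ in $A_0$. So the case $S=F/F_+$ of (2) gives the graded statement. This proves (NS3).

### 6.2. The basis

We use the standard basis theorem [ABW, Theorem II.2.16]. Let $E=\mathbb C^g$, and let $\nu$ be a partition with column lengths $k_1\ge k_2\ge\cdots$. The Schur module $\mathbb S_\nu E$ is the quotient of $\bigotimes_i\Lambda^{k_i}E$ by the relations between adjacent columns. For two adjacent columns, these relations are the kernel of the map from $\Lambda^{k_i}E\otimes\Lambda^{k_{i+1}}E$ onto the corresponding two-column Schur module. The semistandard tableaux of shape $\nu$ form a basis of $\mathbb S_\nu E$.

Let $e_1,\dots,e_g$ be the basis of $E$, and identify $\mathcal D=\operatorname{Sym}E$. Identify $\Lambda^k(\mu_1,\dots,\mu_g)$ with $\Lambda^kE$. By taking complementary indices, with the usual signs, identify $\Lambda^{g-k}(\varepsilon_1,\dots,\varepsilon_g)$ with $\Lambda^kE$ as well. Multiplication by $\varepsilon_j$ then becomes the contraction $\iota_j$.

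The part of $\mathcal D\otimes\Lambda^gV$ with $k$ factors $\mu$ and $s$ derivatives becomes
$$\Lambda^kE\otimes\Lambda^kE\otimes\operatorname{Sym}^sE .$$
Evaluation sends its monomials to the corresponding derivatives of minors of $(\wp_{ij})$, up to sign. By (2), all relations come from $\omega$ and $\delta$. For $k=0$ they leave only the constants. For $k\ge1$ they are as follows.

* The relations from $\omega$ are the image of
$$\Lambda^{k-1}E\otimes\Lambda^{k+1}E\to\Lambda^kE\otimes\Lambda^kE,\qquad x\otimes y\mapsto\sum_j(e_j\wedge x)\otimes\iota_jy .$$
This map is $GL(E)$-equivariant, and it is injective by (9). By Pieri's rule, its image is the kernel of the projection onto $\mathbb S_{(2^k)}E$.
* The relations from $\delta$ are generated by the image of $\Lambda^{k+1}E\to\Lambda^kE\otimes E$, $y\mapsto\sum_j\iota_jy\otimes e_j$, in the second factor and one derivative. These are the relations between columns of lengths $k$ and $1$.

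Commutativity of the derivatives is the relation between two columns of length $1$. Hence, as vector spaces,
$$\mathcal A\cong\mathbb C\oplus\bigoplus_{k=1}^g\bigoplus_{s\ge0}\mathbb S_{(s+2,\,2^{k-1})}E .$$
The semistandard tableaux of these shapes are exactly the index sets in Theorem B. ∎

## 7. Proof of Theorem C

### 7.1. KdV fields

Let $R=\mathbb C[u,u',\dots]$ with $\deg u^{(k)}=k+2$. The homogeneous densities $S_{2j}$ are determined by
$$S_2=-\tfrac12u,\qquad S_{2j+2}'=\tfrac14S_{2j}'''-uS_{2j}'-\tfrac12u'S_{2j}.$$
Up to nonzero constants, the commuting KdV flows are $D_ju^{(k)}=S_{2j}^{(k+1)}$ [N3, §2].

By the recursion, the linear part of $S_{2j}$ is a nonzero multiple of $u^{(2j-2)}$. After rescaling the densities and the flows, we therefore have
$$S_{2j}\equiv u^{(2j-2)},\qquad D_ju^{(k)}\equiv u^{(k+2j-1)}\pmod{\mathfrak m^2}.$$
Apply Lemma 1 with
$$O=\mathbb C[y],\quad O'=\mathbb C[y^2],\quad h_j=y^{2j-1},\quad\lambda(y^{2j-2})=S_{2j},\quad\lambda(y^{2j-1})=u^{(2j-1)}.$$
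This gives $R=\mathcal D\cdot\mathbb C[S_2,S_4,\dots]$, which is part 1.

### 7.2. The Toda chain

We recall the setting of [S], for $m+1\ge2$ particles with canonical variables $p_j,q_j$. The monodromy matrix is
$$M(z)=L_{m+1}(z)\cdots L_1(z),\qquad L_j(z)=\begin{pmatrix}z-p_j&\exp q_j\\-\exp(-q_j)&0\end{pmatrix}.$$
The entry $M_{11}$ is monic of degree $m+1$. Write
$$M_{12}=\beta\,b(z),\qquad M_{21}=\beta^{-1}c(z),\qquad M_{22}=e(z)=\sum_{i=1}^me_iz^{m-i}.$$
Here $\beta=\exp q_1$, $b=z^m+\sum_{i=1}^m b_iz^{m-i}$, and now $\deg_zc\le m$. The *algebra of observables* $\mathcal T$ is generated by the coefficients of $M_{11},b,c,e$. The commuting integrals are the coefficients of $\operatorname{tr}M=z^{m+1}+\sum_it_iz^{m+1-i}$.

Let $[\ ,\ ]$ denote the Poisson bracket in the classical case and the commutator in the quantum case. For a constant $\kappa\ne0$, Sklyanin's relations read
$$(z-w)[M_{ij}(z),M_{kl}(w)]=\kappa\bigl(M_{kj}(z)M_{il}(w)-M_{kj}(w)M_{il}(z)\bigr). \tag{11}$$
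The determinant of $M$, respectively its quantum determinant, equals $1$. We treat the two cases together.

**The filtration.** Give the coefficient of $z^k$ in $M_{ij}$ weight $m+1-k$, and give $\beta^{-1}$ weight $-1$. The nonconstant generators of $\mathcal T$ then have positive weights. Filter $\mathcal T$ by the weight of words in these generators.

The coefficient of $w^{m+1}$ in (11), for $(k,l)=(1,2)$, gives
$$[M_{ij}(z),\beta]=\kappa\,\delta_{j1}M_{i2}(z). \tag{12}$$
In the quantum case, the map $x\mapsto\beta^{-1}x\beta$ therefore fixes $b$ and $e$, and sends $M_{11}$ to $M_{11}+\kappa b$ and $c$ to $c+\kappa e$. So this map and its inverse preserve $\mathcal T$ and its filtration.

The sum $\widetilde{\mathcal T}=\sum_{k\in\mathbb Z}\beta^k\mathcal T$ is direct, since its summands are eigenspaces for simultaneous translation of the $q_j$. It is an algebra, filtered by
$$\widetilde{\mathcal T}_{\le s}=\bigoplus_k\beta^k\mathcal T_{\le s-k}.$$
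This subspace is the span of the words of weight at most $s$ in $\beta^{-1}$ and the coefficients of $M$.

By (11), brackets lower weight by at least one. Thus $\operatorname{gr}\widetilde{\mathcal T}=(\operatorname{gr}\mathcal T)[\beta^{\pm1}]$ is a commutative Poisson algebra in which (11) holds. The top-weight part of the determinant relation is $M_{11}e=bc$.

**The linearized flows.** Put $D(w)=\kappa^{-1}[\,\cdot\,,\operatorname{tr}M(w)]$. The element $t_1$ is minus the total momentum, so it acts trivially on $\mathcal T$. Hence on $\mathcal T$ we have $D(w)=\sum_{j=1}^mD_jw^{m-j}$, where $D_j=\kappa^{-1}[\,\cdot\,,t_{j+1}]$. The $D_j$ induce commuting derivations of $\operatorname{gr}\mathcal T$ of degree $j$, and they annihilate the $t_i$.

In the graded algebra, (11) and (12) give
$$D(w)M(z)=\frac{M(w)M(z)-M(z)M(w)}{z-w},\qquad D(w)\beta=-\beta\,b(w).$$
It follows that
$$D(w)b(z)=\langle b,\ M_{11}-e-zb\rangle,\qquad D(w)e(z)=\langle b,c\rangle. \tag{13}$$

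Let $R=\operatorname{gr}\mathcal T/(t_1,\dots,t_{m+1})$. In $R$ we have $M_{11}=z^{m+1}-e$, and $M_{11}e=bc$ gives $c\equiv ze\pmod{\mathfrak m^2}$. So the $b_i$ and $e_i$ span $\mathfrak m/\mathfrak m^2$. Set $b_i=e_i=0$ for $i>m$. By (5) and (13),
$$D_jb_i\equiv-2e_{i+j-1}-b_{i+j},\qquad D_je_i\equiv e_{i+j}\pmod{\mathfrak m^2}.$$
With $a_i=2e_i+b_{i+1}$, these are the congruences (4) for $r=2$. Corollary 2 gives $R=\mathcal D\cdot\mathbb C[b_1,\dots,b_m]$.

**Conclusion.** By induction on the weight, first $\operatorname{gr}\mathcal T$ and then $\mathcal T$ is spanned by the elements
$$G(t)\,D_1^{k_1}\cdots D_m^{k_m}P(b),$$
where $G$ and $P$ are polynomials. In the classical case this is the assertion of part 2. In the quantum case, expanding the iterated commutators writes each such element as a finite sum of products $G_L(t)P(b)G_R(t)$. ∎
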